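# The Federer–Vol'pert theorem in BD and the endpoint trace inequality for elliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a function of bounded deformation is approximately continuous at $\mathcal H^{n-1}$-almost every point outside its jump set. We also prove the Meyers–Ziemer trace inequality with the symmetric gradient in place of the gradient. Both results hold for every complex-elliptic operator of any order. They follow from a strong $L^1$ estimate for maximal singular integrals of PDE-constrained measures.

## 1. Introduction

Let $n\ge2$. For $U\in L^1_{\rm loc}$, let $S_U$ be the set of points where $U$ has no approximate limit in the $L^1$ sense. Let $J_U\subset S_U$ be the jump set, where $U$ has different approximate limits on the two sides of a hyperplane. For a nonnegative Radon measure $\mu$ on $\mathbb R^n$ put
$$[\mu]_d=\sup_{x,r}r^{-d}\mu(B(x,r)).$$

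Two basic facts about $BV$ are the Federer–Vol'pert theorem, $\mathcal H^{n-1}(S_u\setminus J_u)=0$, and the Meyers–Ziemer inequality [MZ], $\int|u|\,d\mu\le C[\mu]_{n-1}\int|Du|$. Both rest on the coarea formula. That formula is unavailable for the symmetric gradient $\mathcal Eu=\frac12(Du+Du^T)$, and by Ornstein's non-inequality $\|\mathcal Eu\|_1$ does not control $\|Du\|_1$.

Let $\mathbb A$ be a homogeneous operator of order $m$ with constant real coefficients, acting between finite-dimensional spaces $V$ and $W$. It is *elliptic* if its symbol $\mathbb A(\xi)$ is injective for all real $\xi\ne0$. It is *$\mathbb C$-elliptic* if this holds for all complex $\xi\neq0$.

### Previous results

**Discontinuity points.** Let $u\in BD$, that is, $u\in L^1$ and $\mathcal Eu$ is a finite measure.

- Kohn [K] showed that $S_u\setminus J_u$ has zero $(n-1)$-dimensional Riesz capacity, and hence dimension at most $n-1$.
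- Ambrosio, Coscia and Dal Maso [ACD] proved $|\mathcal Eu|(S_u\setminus J_u)=0$. Whether $\mathcal H^{n-1}(S_u\setminus J_u)=0$ remained open. Even $\sigma$-finiteness is recorded as a long-standing conjecture in [AS].
- The capacity estimate was extended to $\mathbb C$-elliptic operators in [AS, DG]. The identity $|\mathbb Au|(S_u\setminus J_u)=0$ is known for operators that admit one-dimensional slicing [AR1]. It is conjectured in [AS] for all first-order $\mathbb C$-elliptic operators.

**Traces.** Gmeineder, Raiţă and Van Schaftingen [GRV] characterised the operators that satisfy trace inequalities for measures of codimension $s<1$. The endpoint $s=1$ is
$$\int|D^{m-1}u|\,d\mu\le C[\mu]_{n-1}\int|\mathbb Au|\,dx,\qquad u\in C_c^\infty(\mathbb R^n;V).\tag{1.1}$$
For general $\mu$ this was known only through the coarea formula, that is, for $\mathbb A=D^m$. For $\mathbb C$-elliptic operators, trace inequalities were known on Lipschitz hypersurfaces [BDG, GRV]. Stolyarov [St] treated a martingale model. See [SSS] for related non-endpoint results and questions.

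### New results

Following [AR2], call $\mathbb A$ *hyperplane vanishing* if for each $P\in W\setminus\{0\}$ there is a linear hyperplane $\pi$ with $P\notin\operatorname{im}\mathbb A(\xi)$ for all $\xi\in\pi$. For $\mathcal E$, take $\pi=\theta^\perp$ with $\theta\cdot P\theta\ne0$. Every $\mathbb C$-elliptic operator is hyperplane vanishing [AR2]; a short proof is given in §6.

**Theorem 1.** *Let $\mathbb A$ be elliptic and hyperplane vanishing.*

*(a) Inequality (1.1) holds for all $\mu$, with $C=C(\mathbb A)$.*

*(b) Let $\Omega$ be open, let $u\in W^{m-1,1}_{\rm loc}(\Omega;V)$, and suppose that $\mathbb Au$ is a Radon measure. Then $U=D^{m-1}u$ satisfies*
$$\mathcal H^{n-1}(S_U\setminus J_U)=0\quad\text{and}\quad|\mathbb Au|(S_U\setminus J_U)=0 .$$

**Corollary 2.**

1. *Every $u\in BD(\Omega)$ satisfies $\mathcal H^{n-1}(S_u\setminus J_u)=0$.*
2. *If $m=1$, then (1.1) holds for all $\mu$ if and only if $\mathbb A$ is $\mathbb C$-elliptic. If $n=2$, it holds if and only if $\mathbb A$ is elliptic and cancelling, meaning $\bigcap_{\xi\ne0}\operatorname{im}\mathbb A(\xi)=\{0\}$.*
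3. *A measure $\mu$ satisfies the strong isoperimetric condition of [Sch] with some constant if and only if every load $g\mu$, with $g$ a bounded Borel vector field, is the divergence of a bounded field of symmetric matrices.*

The condition in part 3 is $\mu(E^+)\le C\operatorname{Per}(E)$ for all $E$ of finite volume, where $E^+$ is the measure-theoretic closure.

We deduce these results from a theorem valid in every codimension. Let $d\in\{1,\dots,n-1\}$. Let $\mathcal L$ be a homogeneous operator of order $q$ with constant real coefficients, acting on $W$-valued maps. Assume the wave cone condition of [ADHR]:
$$\text{for each }P\ne0\text{ there is a }d\text{-plane }\pi\text{ with }\mathcal L(\xi)P\neq0\text{ for all }\xi\in\pi\setminus\{0\}.\tag{H}$$

Let $K\in C^\infty(\mathbb R^n\setminus\{0\})$ be odd and homogeneous of degree $-d$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Put
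$$K_r(y)=\chi(|y|/r)K(y),\qquad T_rf=K_r*f,\qquad T_*f=\sup_{r>0}|T_rf|.$$
For a measure $f$, write $\|f\|$ for its total variation, and set
$$\Theta_f=\{x:\limsup_{r\to0}r^{-d}|f|(B(x,r))>0\}.$$

**Theorem 3.** *Assume (H), and let $f$ be a finite $W$-valued measure on $\mathbb R^n$ with $\mathcal Lf=0$. Then*
$$\int T_*f\,d\mu\le C[\mu]_d\,\|f\|$$
*for all $\mu$, with $C$ independent of $f$ and $\mu$. Moreover, $\lim_{r\to0}T_rf(x)$ exists for $\mathcal H^d$-a.e. $x\notin\Theta_f$.*

### Method

One step resembles Schmidt's cancellation principle [Sch]. In his proof that $\operatorname{Per}(E)-\mu(E^+)$ is lower semicontinuous, the $\mu$-mass that disappears in a limit is paid for by the perimeter that disappears with it.

A similar accounting appears here across scales. Passing to coarser dyadic averages replaces the limit, and the variation lost in averaging replaces the lost perimeter. Inequality (4.1) says that a $\mu$-dependent quantity contracts, except for an amount paid for by lost variation. Since there are no level sets to work with, the case of small loss needs a separate argument, given in §5.

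Several ideas come from elsewhere.

- The dichotomy between loss and flatness, and the use of a concave power of $\mu$, are inspired by the martingale models in [ASW, St].
- Combining an almost constant polar with projections comes from [DR, ADHR].
- The stopping-time construction is a corona decomposition in the sense of [DS].
- The link between $L^2$ projections, conical energy and Lipschitz graphs is from [MO, CT].

### Results used without proof

Besides textbook facts, we use the following.

**(F1)** If $G$ is a $d$-dimensional Lipschitz graph and $\omega$ is any finite measure on $\mathbb R^n$, then $\mathcal H^d(G\cap\{T_*\omega>s\})\le C\|\omega\|/s$. The constant depends on $G$ only through its Lipschitz constant. See [D] for $L^2$ boundedness and [T1, Ch. 2] for the passage to measures.

**(F2)** If $d=n-1$, $G$ is $(n-1)$-rectifiable and $\omega$ is a finite measure, then $\lim_{r\to0}T_r\omega$ exists $\mathcal H^{n-1}$-a.e. on $G$ [Ma, T2].

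Both facts are usually stated for sharp truncations, of which $T_r$ is an average.

**(F3)** [ADHR, Cor. 1.4 and Thm. 1.5] Under the hypotheses of Theorem 3, $|f|\ll\mathcal H^d$, and $f|_{\Theta_f}$ is concentrated on a $d$-rectifiable set. At $\mathcal H^d$-a.e. point $x$ of that set, the measures $r^{-d}f(x+r\,\cdot)$ converge weakly* to a constant vector times $\mathcal H^d$ on a $d$-plane.

## 2. Variation lost under averaging

In §§2–5, $f\ne0$ is as in Theorem 3, $\mu$ has compact support, and $[\mu]_d\le1$. Constants in $\lesssim$ depend only on $n,d,\mathcal L,K,\chi$.

Fix a power of two $\ell_0>\operatorname{diam}\operatorname{spt}\mu$. We use a translate of the grid of half-open dyadic cubes, chosen in Lemma 4. A cube $Q$ has side $\ell(Q)$, centre $x_Q$ and $j$-th ancestor $Q^{(j)}$. Its concentric dilates are written $\lambda Q$.

Let $\operatorname{var}_j(Q)=\sum|f(S)|$, summed over the dyadic $S\subset Q$ of side $2^{-j}\ell(Q)$. This is nondecreasing in $j$. Define
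$$N(Q)=\sum_{j\ge0}2^{-j-1}\operatorname{var}_j(Q),\qquad b(Q)=N(Q)-|f(Q)|.$$
Then $|f(Q)|\le N(Q)\le|f|(Q)$ and
$$\sum_{S\text{ child of }Q}N(S)=N(Q)+b(Q)\le2N(Q).\tag{2.1}$$
Summing over the $3^n$ dyadic cubes $S$ of side $\ell(Q)$ in $3Q$, put
$$N(3Q)=\sum_SN(S),\qquad b'(Q)=\sum_S|f(S)|-|f(3Q)|\ge0 .$$

**Lemma 4.** *The grid can be chosen so that $\sum_{\ell(Q)\le\ell_0}(b(Q)+b'(Q))\lesssim\|f\|$.*

*Proof.* By (2.1), the sum of the $b(Q)$ telescopes and is at most $\|f\|$.

The quantity $b'(Q)$ can only increase if $3Q$ is replaced by the cube of side $4\ell(Q)$ with the same lower corner. Let
$$v(\ell)=\ell^{-n}\int|f(x+[0,\ell)^n)|\,dx\le\|f\|.$$
Translate the grid by a uniformly random vector in $[0,\ell_0)^n$. The mean of $\sum_{\ell(Q)=\ell}b'(Q)$ is then at most $4^n(v(\ell)-v(4\ell))$. This also telescopes. ∎

Define the densities
$$a(Q)=\frac{N(3Q)}{\ell(Q)^d},\qquad a^*(Q)=\sup_{j\ge0}2^{-j/2}a(Q^{(j)}).$$
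We have $0<a^*(Q)\le\|f\|\ell(Q)^{-d}$. Call $Q$ *regular* if $a^*(Q)=a(Q)$. If $Q$ is not regular, then $a^*(Q)=2^{-1/2}a^*(Q^{(1)})$. By (2.1),
$$a(Q)\le2^{d+1}a(Q^{(1)}),\qquad a^*(Q)\le2^{d+1}a^*(Q^{(1)}).\tag{2.2}$$
If $S\subset\lambda Q$ and $\ell(S)=\ell(Q)$, then $3S^{(j)}\subset3Q^{(j+i)}$ for all $j$ and some $i=i(\lambda)$. Hence
$$a^*(S)\le C_\lambda a^*(Q).\tag{2.3}$$

**Lemma 5.** *Let $\zeta\in C^1(\mathbb R^n)$ and $\ell=\ell(Q)$.*

*(a) $\ \big|\int_Q\zeta\,df-\zeta(x_Q)f(Q)\big|\lesssim\ell N(Q)\sup_Q|\nabla\zeta|$.*

*(b) Let $X$ be $\mathbb R^n$ or $\mathbb R^n\setminus3Q$. Suppose that on $X$*
$$|\zeta(y)|+(\ell+|y-x_Q|)|\nabla\zeta(y)|\le\ell\,(\ell+|y-x_Q|)^{-d-1}.$$
*Then $|\int_X\zeta\,df|\lesssim a^*(Q)$.*

*Proof.* (a) The sums $\sum\zeta(x_S)f(S)$ over the subcubes of side $2^{-j}\ell$ converge to $\int_Q\zeta\,df$. Consecutive sums differ by $\lesssim2^{-j}\ell\operatorname{var}_{j+1}(Q)\sup_Q|\nabla\zeta|$.

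(b) The set $3Q^{(j+1)}\setminus3Q^{(j)}$ is a union of dyadic cubes of side $2^j\ell$, at distance at least $2^j\ell$ from $Q$. By (a) and (2.1), it contributes $\lesssim2^{-j}a(Q^{(j+1)})\lesssim2^{-j/2}a^*(Q)$. When $X=\mathbb R^n$, the cube $3Q$ contributes a further $\lesssim a(Q)$. ∎

Set $t(Q)=T_{\ell(Q)}f(x_Q)$. Applying (b) to $K_r(x-\cdot)-K_{\ell(Q)}(x_Q-\cdot)$ gives
$$|T_rf(x)-t(Q)|\lesssim a^*(Q)\qquad\text{for }x\in Q,\quad\ell(Q)/2\le r\le\ell(Q).\tag{2.4}$$
In particular, $|t(S)-t(Q)|\lesssim a^*(Q)$ for every child $S$ of $Q$.

## 3. Trees

We use five parameters. An odd integer $\lambda\ge5$ and a number $0<\eta<1/(100n)$ are fixed in §5; they depend only on $n,d,\mathcal L$. Then we choose $\Lambda\ge2$, and finally $\Lambda'$ and $\varepsilon$. Constants in $\lesssim$ never depend on $\Lambda,\Lambda',\varepsilon$.

Given a dyadic cube $R$, put $\alpha=a^*(R)$. We build $\operatorname{Tree}(R)$ one generation at a time. It contains $R$, which is not stopped, and it contains all children of its unstopped cubes. A cube $Q\in\operatorname{Tree}(R)\setminus\{R\}$ is a *seed* if it is regular and
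$$a(Q)<\alpha/\Lambda,\qquad\text{or}\qquad a(Q)>\Lambda\alpha,\qquad\text{or}\qquad|t(Q)-t(R)|>\Lambda'\alpha .$$
A cube of the tree is *stopped* if it lies in $\lambda Q$ for a seed $Q$ of the same size. The stopped cubes form a disjoint family $\operatorname{Stop}(R)$.

**Lemma 6.**

1. *Every $Q\in\operatorname{Tree}(R)$ has $a^*(Q)\lesssim\Lambda\alpha$ and $|t(Q)-t(R)|\lesssim(\Lambda+\Lambda')\alpha$.*
2. *If $Q,Q'$ are seeds and $\ell(Q')<\ell(Q)$, then $Q'\cap\lambda Q=\emptyset$. Hence the cubes $3Q$, for $Q$ a seed, have overlap at most $3^n$.*
3. *If $Q$ is a seed with $a(Q)\ge\alpha/\Lambda$, and $Q\subset S\subset R$, then $a(S)\ge c_\Lambda\alpha$ with $c_\Lambda>0$.*

*Proof.* (1) An unstopped regular cube other than $R$ is not a seed, and $a^*$ decreases on passing to a non-regular child. By induction, unstopped cubes have $a^*\le\Lambda\alpha$. Now use (2.2).

For the second bound, let $Q\ne R$, and let $Q'$ be its smallest strict ancestor that is regular or equals $R$. Then $|t(Q')-t(R)|\le\Lambda'\alpha$. Between $Q'$ and $Q$, the values of $a^*$ decay geometrically, so we can sum (2.4).

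(2) Otherwise the ancestor of $Q'$ of side $\ell(Q)$ would be stopped.

(3) For $S\neq Q$, let $S'$ be the largest regular cube with $Q\subset S'\subsetneq S$. Say it lies $j$ generations below $S$. It either equals $Q$ or is not a seed, so
$$\alpha/\Lambda\le a(S')\le2^{d+1}2^{-(j-1)/2}\Lambda\alpha .$$
This bounds $j$ in terms of $\Lambda$, and (2.2) gives the claim. ∎

The variation lost in the tree is
$$\operatorname{Loss}(R)=\sum_{Q\in\operatorname{Tree}(R)}\Big(b'(Q)+\sum_{\substack{S\subset3Q\\ \eta^2\ell(Q)<\ell(S)\le\ell(Q)}}b(S)\Big).$$

**Proposition 7.** *(a) For every $R$,*
$$\sum_{Q\text{ seed}}N(3Q)\le3^n\big(\alpha\ell(R)^d+\operatorname{Loss}(R)\big).$$
*(b) For every $\Lambda\ge2$ there are $\Lambda'$ and $\varepsilon\in(0,1)$, independent of $f$ and $R$, such that $\operatorname{Loss}(R)\le\varepsilon\alpha\ell(R)^d$ implies*
$$\sum_{Q\text{ seed},\ a(Q)\ge\alpha/\Lambda}N(3Q)\lesssim\Lambda^{-1}\alpha\ell(R)^d .$$

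## 4. Proof of Theorem 3, assuming Proposition 7

Define
$$\Phi(Q)=a^*(Q)\,\ell(Q)^{2d/3}\mu(Q)^{1/3}.$$
Since $[\mu]_d\le1$, we have $a^*(Q)\mu(Q)\lesssim\Phi(Q)\lesssim a^*(Q)\ell(Q)^d$. We claim that, for a suitable $\Lambda$,
$$\sum_{S\in\operatorname{Stop}(R)}\Phi(S)\le\tfrac12\Phi(R)+C\varepsilon^{-1}\operatorname{Loss}(R).\tag{4.1}$$

Seeds are regular, so (2.3) gives, for $p\in\{1,\frac32\}$,
$$\sum_{S\in\operatorname{Stop}(R)}a^*(S)^p\ell(S)^d\lesssim\sum_{Q\text{ seed}}a(Q)^{p-1}N(3Q).\tag{4.2}$$
If $\operatorname{Loss}(R)>\varepsilon\alpha\ell(R)^d$, then (4.1) follows from the case $p=1$ and Proposition 7(a).

Otherwise take $p=\frac32$. Apply Proposition 7(a) to the seeds with $a(Q)<\alpha/\Lambda$. Apply Proposition 7(b) and the bound $a(Q)\lesssim\Lambda\alpha$ to the others. The right side of (4.2) is then $\lesssim\Lambda^{-1/2}\alpha^{3/2}\ell(R)^d$. Hölder's inequality gives
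$$\sum_{S\in\operatorname{Stop}(R)}\Phi(S)\le\Big(\sum_Sa^*(S)^{3/2}\ell(S)^d\Big)^{2/3}\mu(R)^{1/3}\lesssim\Lambda^{-1/3}\Phi(R).$$
A large $\Lambda$ yields (4.1). All parameters are now fixed, and for the rest of this section $C$ may depend on them.

At most $2^n$ cubes of side $\ell_0$ meet $\operatorname{spt}\mu$. Call them *roots*, and recursively call the stopped cubes of a root *roots* too. Each dyadic cube lies in at most two of the resulting trees. Lemma 4 therefore gives $\sum_{R\text{ root}}\operatorname{Loss}(R)\le C\|f\|$.

The initial roots have $\Phi\lesssim\|f\|$. Summing (4.1) over generations gives $\sum_{R\text{ root}}\Phi(R)\le C\|f\|$. Hence
$$\Psi=\sum_{R\text{ root}}a^*(R)\mathbf 1_R\qquad\text{satisfies}\qquad\int\Psi\,d\mu\le C\|f\|.$$

By Lemma 6(1) and (2.4),
$$|T_rf(x)-t(R)|\le Ca^*(R)\quad\text{if }x\in Q\in\operatorname{Tree}(R),\quad\ell(Q)/2\le r\le\ell(Q).\tag{4.3}$$
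Also $|T_rf|\lesssim\ell_0^{-d}\|f\|$ for $r\ge\ell_0$. Thus $T_*f\le C\Psi+C\ell_0^{-d}\|f\|$ on $\operatorname{spt}\mu$. Since $\mu(\mathbb R^n)\lesssim\ell_0^d$, the inequality of Theorem 3 follows. Monotone convergence removes the assumption of compact support.

Now let $x\in\operatorname{spt}\mu\setminus\Theta_f$ with $\Psi(x)<\infty$. If $x$ lies in infinitely many roots, then $T_rf(x)$ is Cauchy by (4.3).

Otherwise let $R$ be the last root containing $x$. All cubes $Q$ with $x\in Q\subsetneq R$ are unstopped, so the regular ones have $a(Q)\ge a^*(R)/\Lambda>0$. But $a(Q)\to0$ because $x\notin\Theta_f$. So only finitely many of these cubes are regular, and $a^*(Q)$ eventually decays geometrically. By (2.4), $T_rf(x)$ converges.

The Borel set of points outside $\Theta_f$ at which $T_rf$ diverges is therefore null for every compactly supported $\mu$ with $[\mu]_d<\infty$. By Frostman's lemma it is $\mathcal H^d$-null. ∎

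## 5. Proof of Proposition 7

By scaling, assume $\ell(R)=\alpha=1$. It suffices to bound the sums over an arbitrary finite nonempty family $\mathcal F$ of seeds. Let $\mathcal A$ consist of all dyadic $S$ with $Q\subset S\subset R$ for some $Q\in\mathcal F$.

### Step 1. Discretisation

Call a dyadic cube $S$ *split* if $S\subset3Q$ and $\eta^2\ell(Q)<\ell(S)\le\ell(Q)$ for some $Q\in\mathcal A$. The $3^n$ unit cubes of $3R$ are split, and the parent of any other split cube is split.

The non-split children of split cubes will be called *cells*. They form a finite partition of $3R$. A cell meeting $3Q$, with $Q\in\mathcal A$, has side at most $\eta^2\ell(Q)$. Summing over cells $c$, put
$$\sigma=\sum_cN(c)\delta_{x_c},\qquad F=\sum_cf(c)\delta_{x_c}.$$
Then $|F|\le\sigma$. By (2.1),
$$\|\sigma\|=N(3R)+\sum_{S\text{ split}}b(S)\le1+\operatorname{Loss}(R),\qquad N(3Q)\le\sigma(3Q)\quad(Q\in\mathcal A).\tag{5.1}$$
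Together with Lemma 6(2), this proves part (a).

From now on assume that $\operatorname{Loss}(R)\le\varepsilon$ and that $a(Q)\ge1/\Lambda$ for all $Q\in\mathcal F$. In particular, $\|\sigma\|\le2$.

Choose a unit vector $P$ with $P\cdot f(3R)=|f(3R)|$, and define the error measure $e=|F-P\sigma|$. By (5.1) and the definitions of $b$ and $b'$,
$$\sum_c\big(N(c)-P\cdot f(c)\big)=\|\sigma\|-|f(3R)|\le2\varepsilon .$$
Moreover, $|f(c)-PN(c)|^2\le2N(c)(N(c)-P\cdot f(c))$. Cauchy–Schwarz and the triangle inequality give, respectively,
$$\|e\|\le3\sqrt\varepsilon,\qquad\sigma(S)\le N(S)+e(S)\quad\text{for split }S.\tag{5.2}$$

### Step 2. Removing cubes with large error

For $S\in\mathcal A$, let $S^\sharp$ be the smaller of $S^{(2)}$ and $R$. Then $9S\cap3R\subset3S^\sharp$. Greedy selection by size gives:

**(V)** Every $\mathcal X\subset\mathcal A$ contains cubes $S_i$ such that the $3S_i$ are disjoint and $\bigcup_{S\in\mathcal X}3S\subset\bigcup_i3S_i^\sharp$.

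Call $S\in\mathcal A$ *bad* if $e(3S)>\varepsilon^{1/4}\ell(S)^d$, and apply (V) to the bad cubes. Then $\sum_i\ell(S_i)^d\le3\varepsilon^{1/4}$.

Partition $\bigcup_i3S_i^\sharp$ into the maximal cubes among the dyadic cubes that make up the $3S_i^\sharp$. By (5.2) and Lemma 6(1),
$$\sigma\Big(\bigcup_{S\text{ bad}}3S\Big)\le\sum_iN(3S_i^\sharp)+\|e\|\lesssim\Lambda\varepsilon^{1/4}.$$
So if $\varepsilon\le\Lambda^{-8}$, the seeds contained in bad cubes contribute $\lesssim1/\Lambda$ to $\sum N(3Q)$.

Let $\mathcal G$ be the family of remaining seeds in $\mathcal F$, which we may assume nonempty. Let $\mathcal B\subset\mathcal A$ consist of these seeds and their ancestors up to $R$. By Lemma 6(3),
$$\sigma(3S)\ge c_\Lambda\ell(S)^d,\qquad e(3S)\le\varepsilon^{1/4}\ell(S)^d\qquad(S\in\mathcal B).\tag{5.3}$$

Define the positive $\eta$-Lipschitz function
$$\rho(x)=\eta\min_{S\in\mathcal B}\big(\ell(S)+\operatorname{dist}(x,S)\big).$$
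For $x\in3R$, let $Q_x$ be a smallest cube in $\mathcal B$ with $x\in3Q_x$. For any $S\in\mathcal B$, the smallest dyadic $S'\supset S$ with $x\in3S'$ has $\ell(S')\le2(\ell(S)+\operatorname{dist}(x,S))$. Consequently,
$$\rho\le\ell(S)\text{ on }3S\ \ (S\in\mathcal B),\qquad\eta\ell(Q_x)\le2\rho(x),\qquad\ell(c)\le2\eta\rho(x)\ \ (x\in c).\tag{5.4}$$

Fix an even $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$ and $\int\varphi=1$. Write $\varphi_s=s^{-n}\varphi(\cdot/s)$. For a measure $\omega$ carried by the centres of the cells, put
$$\tilde\omega=\int\varphi_{\rho(y)}(\cdot-y)\,d\omega(y).$$
For $S\in\mathcal B$, this smoothing keeps the mass of $3S$ inside $5S$.

### Step 3. An energy bound

By (H) and compactness of the unit sphere of $W$, we can choose a $d$-plane $\pi_0$ and a smooth probability density $w$ on the Grassmannian of $d$-planes such that $w(\pi_0)>0$ and
$$|\mathcal L(\xi)P|\ge c_0|\xi|^q\qquad\text{for }\xi\in\pi\in\operatorname{spt}w.\tag{5.5}$$
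The pair $(\pi_0,w)$ can be taken from a finite list depending only on $\mathcal L$. All constants below are therefore uniform in $P$.

Let $p_\pi$ denote the orthogonal projection onto $\pi$, and also the push-forward of densities under it. By Fubini's and Plancherel's theorems,
$$\|g\|_*^2:=\int\|p_\pi g\|_{L^2(\pi)}^2\,w(\pi)\,d\pi=\iint k(x-y)\,g(x)\cdot g(y)\,dx\,dy=\int h\,|\hat g|^2\,d\xi .$$
Up to positive constants, $k(y)$ is $|y|^{-d}$ times the mean of $w$ over the planes orthogonal to $y$. Likewise, $h(\xi)$ is $|\xi|^{d-n}$ times the mean of $w$ over the planes containing $\xi$. Both functions are nonnegative, even, homogeneous and smooth away from $0$.

Write $\Gamma_\kappa=\{y\ne0:|p_{\pi_0}y|\le\kappa|y|\}$. Since $w(\pi_0)>0$, there is $\kappa>0$ with
$$k(y)\gtrsim|y|^{-d}\qquad\text{on }\Gamma_{2\kappa}.\tag{5.6}$$
Finally, put
$$\vartheta(x)=\sup_{r\ge\rho(x)}r^{-d}\sigma(B(x,r)),\qquad\mathcal J=\int\vartheta\,d\sigma.$$

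**Lemma 8.** *One can fix $\eta$, depending only on $n,d,\mathcal L$, so that $\mathcal J\lesssim\|\tilde\sigma\|_*^2\lesssim1$ whenever $\varepsilon$ is small enough in terms of $\Lambda$.*

*Proof.* Until the last line of the proof, constants in $\lesssim$ are independent of $\eta$. Fix a $d$-plane $\pi$. Let $g=p_\pi\tilde\sigma$, and let $M$ be the Hardy–Littlewood maximal operator on $\pi$.

*(i) $\mathcal J\lesssim\|\tilde\sigma\|_*^2$.*

If $r\ge\rho(x)$, the smoothing keeps the mass of $B(x,r)$ inside $B(x,3r)$. Hence $\vartheta(x)\lesssim Mg(p_\pi z)$ for $z\in B(x,\rho(x))$. Integrating against $\varphi_{\rho(x)}(z-x)\,dz\,d\sigma(x)$ gives
$$\mathcal J\lesssim\int g\,Mg\lesssim\|g\|_2^2.$$
Now average over $\pi$.

*(ii) $\|\tilde e\|_*\le C_{\eta,\Lambda}\,\varepsilon^{1/4}\|\tilde\sigma\|_*$.*

Let $0\le\psi\in L^2(\pi)$, and put $\psi_x=\int\varphi_{\rho(x)}(z-x)\psi(p_\pi z)\,dz$. By (5.4), $M\psi\circ p_\pi\ge c_\eta\psi_x$ on $5Q_x$. For $s>0$, apply (V) to $\{Q_x:x\in3R,\ \psi_x>s\}$. By (5.3),
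$$e(\{x:\psi_x>s\})\le\sum_ie(3S_i^\sharp)\lesssim\frac{\varepsilon^{1/4}}{c_\Lambda}\,\sigma\Big(\bigcup_i3S_i\Big)\le\frac{\varepsilon^{1/4}}{c_\Lambda}\int_{\{M\psi>c_\eta s\}}g .$$
Integration in $s$ gives $\int\psi\,p_\pi\tilde e\le C_{\eta,\Lambda}\varepsilon^{1/4}\int g\,M\psi$. The claim follows from the maximal theorem, duality and averaging over $\pi$.

*(iii) Use of the equation.*

Let $Z$ be the matrix kernel with
$$\hat Z(\xi)=h(\xi)|\xi|^{-2q}\mathcal L(\xi)^T\mathcal L(\xi).$$
It is real, even, smooth away from $0$ and homogeneous of degree $-d$. The function $Z_{s,t}(y)=Z*\varphi_s*\varphi_t(y)$ is smooth and jointly homogeneous of degree $-d$ in $(s,t,y)\neq0$. Its derivatives of order $j$ are therefore $O((s+t+|y|)^{-d-j})$.

Since $\mathcal L(\xi)\hat f(\xi)=0$, we have $Z_{s,s}*f=0$ for every $s>0$. Consider
$$I=\int h\,|\xi|^{-2q}\big|\mathcal L(\xi)\widehat{\tilde F}\big|^2d\xi=\iint dF(x)\cdot Z_{\rho(x),\rho(y)}(x-y)\,dF(y).$$
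We claim that
$$I\le C_\eta+C\eta^{1/2}\mathcal J,\tag{5.7}$$
with $C$ independent of $\eta$.

Fix $x\in3R$ and let $s=\rho(x)\le1$. The function $\zeta=Z_{s,s}(x-\cdot)-Z_{1,1}(x-\cdot)$ satisfies $\int\zeta\,df=0$. For $y\notin3R$,
$$s+|x-y|\ge\eta\operatorname{dist}(y,R)\gtrsim\eta(1+|y-x_R|).$$
So Lemma 5(b) gives $|\int_{\mathbb R^n\setminus3R}\zeta\,df|\le C_\eta$. Lemma 5(a) gives $|\int_{3R}Z_{1,1}(x-y)\,df(y)|\lesssim1$. Hence
$$\Big|\int_{3R}Z_{s,s}(x-y)\,df(y)\Big|\le C_\eta.\tag{5.8}$$

Put $\Delta=\rho(x)+\rho(y)+|x-y|$, so that $\Delta\le2(s+|x-y|)$. We make two replacements in (5.8).

- Replacing $f$ by $F$ costs $\lesssim\int\eta\rho(y)\Delta^{-d-1}d\sigma(y)$, by Lemma 5(a) and (5.4).
- Replacing $Z_{s,s}$ by $Z_{s,\rho(y)}$ then costs $\lesssim\int|\rho(x)-\rho(y)|\Delta^{-d-1}d\sigma(y)$.

Both $\eta\rho(y)$ and $|\rho(x)-\rho(y)|$ are at most $(\eta\Delta)^{1/2}(\rho(x)+\rho(y))^{1/2}$. Integrate in $x$, using $|F|\le\sigma$ and the symmetry of this bound. We obtain
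$$I\le C_\eta+C\eta^{1/2}\iint\frac{\rho(x)^{1/2}}{(\rho(x)+|x-y|)^{d+1/2}}\,d\sigma(y)\,d\sigma(x).$$
Summing over dyadic annuli bounds the inner integral by $C\vartheta(x)$. This proves (5.7).

*(iv) Absorption.*

We have $|\tilde F-P\tilde\sigma|\le\tilde e$ and $k\ge0$, so $\|\tilde F-P\tilde\sigma\|_*\le\|\tilde e\|_*$. By (5.5),
$$c_0\|\tilde\sigma\|_*\le I^{1/2}+C\|\tilde e\|_*.$$
Combining this with (i), (ii) and (5.7) gives
$$\|\tilde\sigma\|_*^2\le C_\eta+\big(C\eta^{1/2}+C_{\eta,\Lambda}\varepsilon^{1/2}\big)\|\tilde\sigma\|_*^2 .$$
The left side is finite because $\tilde\sigma\in C_c^\infty$. Fix $\eta$, and then take $\varepsilon$ small, so that the bracket is at most $\frac12$. ∎

### Step 4. Seeds of high density

If $Q\in\mathcal G$ and $a(Q)>\Lambda$, then $\vartheta\gtrsim\Lambda$ on $3Q$, by (5.1) and (5.4). Bounded overlap and Lemma 8 give
$$\sum_{Q\in\mathcal G,\ a(Q)>\Lambda}N(3Q)\lesssim\mathcal J/\Lambda\lesssim1/\Lambda .$$

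Every other seed in $\mathcal G$ belongs to
$$\mathcal G'=\{Q\in\mathcal G:|t(Q)-t(R)|>\Lambda'\}.$$
Since $N(3Q)\lesssim\Lambda\ell(Q)^d$, it remains to show that, for large $\Lambda'$,
$$\sum_{Q\in\mathcal G'}\ell(Q)^d\le2\Lambda^{-2}.\tag{5.9}$$
None of the constants in Step 5 depends on $\Lambda'$.

### Step 5. A Lipschitz graph through many seeds

Say that $Q,Q'\in\mathcal G$ *conflict at scale $j\in\mathbb Z$* if
$$x_Q-x_{Q'}\in\Gamma_\kappa\qquad\text{and}\qquad2^{-j}\le|x_Q-x_{Q'}|<2^{1-j}.$$
Let $\nu(Q)$ be the number of scales at which $Q$ has a conflict. We claim that
$$\sum_{Q\in\mathcal G}\nu(Q)\ell(Q)^d\le C_\Lambda.\tag{5.10}$$

Consider a conflict, and let $r=|x_Q-x_{Q'}|$. Seeds are disjoint, so $r\ge\ell(Q)/2$. The conflicts with $r<\lambda\ell(Q)/2$ thus occupy a bounded number of scales.

For the other conflicts, Lemma 6(2) shows that also $r\ge\lambda\ell(Q')/2$. Provided $\lambda\ge2\sqrt n$, there is then $S\in\mathcal B$ with $S\supset Q'$ and $r/\lambda<\ell(S)\le2r/\lambda$. For $z\in5Q$ and $y\in5S$,
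$$z-y=x_Q-x_{Q'}+O(r/\lambda).$$
Fix $\lambda=\lambda(n,\kappa)$ so large that this forces $z-y\in\Gamma_{2\kappa}$ and $r/2\le|z-y|\le2r$. By (5.3) and (5.6),
$$\int_{r/2\le|z-y|\le2r}k(z-y)\tilde\sigma(y)\,dy\gtrsim c_\Lambda .$$

Taking one conflict for each scale gives annuli of bounded overlap. Hence $\nu(Q)\le C_\Lambda(1+k*\tilde\sigma)$ on $5Q$. Integrate this against the smoothing of $\sigma|_{3Q}$, which has mass at least $\ell(Q)^d/\Lambda$, and sum over $Q$. Lemma 6(2) and Lemma 8 give (5.10).

Choose $\nu_0=\nu_0(\Lambda)$ so that the seeds with $\nu(Q)>\nu_0$ satisfy $\sum\ell(Q)^d\le\Lambda^{-2}$. We make a random selection among the remaining seeds of $\mathcal G'$.

For each $j$, tile $\mathbb R^n$ by cubes of diameter $2^{-j-1}$, and toss an independent fair coin for each tile. Keep $Q$ if, at each of its conflict scales $j$, the tile containing $x_Q$ shows heads and all other tiles meeting $B(x_Q,2^{1-j})$ show tails.

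Each seed is kept with probability at least $2^{-C\nu_0}$, and two conflicting seeds are never both kept. So there is a conflict-free family $\mathcal G''\subset\mathcal G'$ with
$$\sum_{\mathcal G'}\ell(Q)^d\le\Lambda^{-2}+2^{C\nu_0}\sum_{\mathcal G''}\ell(Q)^d.\tag{5.11}$$
By Kirszbraun's theorem, the centres of the cubes in $\mathcal G''$ lie on a graph $G$ over $\pi_0$ with Lipschitz constant at most $1/\kappa$. In particular, $\mathcal H^d(G\cap Q)\gtrsim\ell(Q)^d$ for $Q\in\mathcal G''$.

### Step 6. Conclusion

Let $z\in Q\in\mathcal G''$ and $\ell=\ell(Q)$. By (2.4) and Lemma 6(1),
$$|T_\ell f(z)-T_1f(z)|\ge\Lambda'-C\Lambda .$$
The kernel $y\mapsto(K_\ell-K_1)(z-y)$ vanishes outside $3R$, and its gradient is $O((\ell+|z-y|)^{-d-1})$.

For $y$ in a cell $c$, (5.4) gives $\ell(c)\le2\eta^2(\ell+|z-y|)$. Hence $\ell(c)+|z-x_c|\lesssim\ell+|z-y|$. By Lemma 5(a), replacing $f$ by $F$ changes $T_\ell f(z)-T_1f(z)$ by at most a constant times
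$$Y(z)=\sum_c\frac{N(c)\,\ell(c)}{(\ell(c)+|z-x_c|)^{d+1}}.$$
Since $\mathcal H^d(G\cap B(x,r))\lesssim r^d$, we have $\int_GY\,d\mathcal H^d\lesssim\|\sigma\|\le2$.

If $\Lambda'\ge2C\Lambda$, then $T_*F+Y\gtrsim\Lambda'$ on every $Q\in\mathcal G''$. These cubes are disjoint. By (F1) and Chebyshev's inequality,
$$\sum_{\mathcal G''}\ell(Q)^d\lesssim\mathcal H^d\big(G\cap\{T_*F+Y\gtrsim\Lambda'\}\big)\lesssim1/\Lambda' .$$
For $\Lambda'$ large in terms of $\Lambda$, (5.11) now gives (5.9). This proves Proposition 7, and with it Theorem 3. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Take $d=n-1$. As in [VS], define $\mathcal L$ by the symbol
$$\mathcal L=\det(\mathbb A^T\mathbb A)\,\mathrm{Id}-\mathbb A\operatorname{adj}(\mathbb A^T\mathbb A)\,\mathbb A^T .$$
By ellipticity, $\ker\mathcal L(\xi)=\operatorname{im}\mathbb A(\xi)$ for $\xi\ne0$. So $\mathcal L\mathbb A=0$, and hyperplane vanishing is exactly condition (H).

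Suppose that $u$ has compact support and that $f=\mathbb Au$ is a finite measure. Then $U=D^{m-1}u=K*f$, where
$$\hat K(\xi)=(2\pi i)^{-1}\,\xi^{\otimes(m-1)}\otimes\big(\mathbb A(\xi)^T\mathbb A(\xi)\big)^{-1}\mathbb A(\xi)^T .$$
This symbol is odd, smooth away from $0$ and homogeneous of degree $-1$. So $K$ is odd, smooth away from $0$ and homogeneous of degree $1-n$. Theorem 3 applies to each of its entries.

**Proof of Theorem 1(a).** For smooth $u$, $T_rf\to U$ everywhere. Hence $|U|\le T_*f$, and Theorem 3 gives (1.1). ∎

**Proof of Theorem 1(b).** The statement is local. Multiplying $u$ by a cutoff changes $\mathbb Au$ only by a smooth factor and $L^1$ terms, so we may assume that $u$ has compact support.

For $\mathcal H^{n-1}$-a.e. $x$, the upper $(n-1)$-density of $|f|$ is finite. At such a point, the measures $f_r=r^{1-n}f(x+r\,\cdot)$ satisfy $|f_r|(B(0,s))\le C_xs^{n-1}$ for all $r,s>0$. Moreover,
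$$U(x+rz)-T_rf(x)=\int H(z,y)\,df_r(y),\qquad H(z,y)=K(z-y)-K_1(-y).$$
The map $y\mapsto H(\cdot,y)$ is continuous into $L^1(B(0,1))$, with norm $O((1+|y|)^{-n})$. Therefore, if $f_r\to f_0$ locally weakly*, then
$$U(x+r\,\cdot)-T_rf(x)\longrightarrow\int H(\cdot,y)\,df_0(y)\qquad\text{in }L^1(B(0,1)).\tag{6.1}$$
Indeed, the tails are uniformly small. On compact sets, a partition of unity approximates $y\mapsto H(\cdot,y)$ uniformly by maps with finite-dimensional range.

*Points outside $\Theta_f$.* Here $f_0=0$. By Theorem 3, $T_rf(x)$ converges for $\mathcal H^{n-1}$-a.e. such $x$. Then (6.1) shows that $x\notin S_U$.

*Points of $\Theta_f$.* By the density theorem [AFP, Thm. 2.56], every $|f|$-null subset of $\Theta_f$ is $\mathcal H^{n-1}$-null. So (F3) and (F2) apply at $\mathcal H^{n-1}$-a.e. $x\in\Theta_f$. At such a point $T_rf(x)$ converges, and $f_0=P\,\mathcal H^{n-1}|_\pi$ for a vector $P$ and a hyperplane $\pi$. Since $K_1$ is odd, the limit in (6.1) is
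$$z\mapsto\lim_{s\to\infty}\int_{\pi\cap B(0,s)}K(z-y)P\,d\mathcal H^{n-1}(y).$$
This function is invariant under translations along $\pi$ and is homogeneous of degree $0$. It is therefore constant on each side of $\pi$. Hence $x\in J_U$ or $x\notin S_U$.

This proves $\mathcal H^{n-1}(S_U\setminus J_U)=0$. The second assertion follows from $|f|\ll\mathcal H^{n-1}$, which is part of (F3). ∎

**$\mathbb C$-elliptic operators are hyperplane vanishing.** We include a proof of this fact from [AR2]. Fix $P\ne0$. The points $[\xi]\in\mathbb{CP}^{n-1}$ with $P\in\operatorname{im}\mathbb A(\xi)$ form an algebraic set. On it, let $v(\xi)$ be the unique solution of $\mathbb A(\xi)v=P$.

By Cramer's rule, $v(\xi)\otimes\xi^{\otimes m}$ is a regular function of $[\xi]$. It is therefore constant on each irreducible component. It is nonzero and determines $[\xi]$, so the set is finite. Some real hyperplane avoids its finitely many real directions. ∎

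**Proof of Corollary 2.** Part 1 is Theorem 1(b) for $\mathcal E$.

In part 2, necessity is proved in [GRV, Prop. 1.3 and Thm. 1.4], already for surface measures on hyperplanes. Sufficiency is Theorem 1(a), since for $n=2$ cancelling and hyperplane vanishing are the same condition.

For part 3, testing the isoperimetric condition on balls gives $[\mu]_{n-1}<\infty$. By Theorem 1(a), the functional $\mathcal Eu\mapsto-\int u\cdot g\,d\mu$, defined for $u\in C_c^\infty$, is bounded in the $L^1$ norm. The Hahn–Banach theorem gives a symmetric matrix field $\tau$ with
$$\operatorname{div}\tau=g\mu,\qquad\|\tau\|_\infty\le C[\mu]_{n-1}\sup|g| .$$
Conversely, take $g$ to be the first coordinate vector. The first row of $\tau$ is then a bounded field with divergence $\mu$, which implies the isoperimetric condition by [Sch, Thm. 7.5]. ∎

**What remains open.** When $m\ge2$ and $n\ge3$, we do not know whether ellipticity together with the strong cancellation condition of [GRV], both of which are necessary, already implies (1.1).

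## References

[ACD] L. Ambrosio, A. Coscia, G. Dal Maso, *Fine properties of functions with bounded deformation*, Arch. Ration. Mech. Anal. 139 (1997).

[ADHR] A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, *Dimensional estimates and rectifiability for measures satisfying linear PDE constraints*, Geom. Funct. Anal. 29 (2019); arXiv:1811.01847.

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[AR1] A. Arroyo-Rabasa, *Slicing and fine properties for functions with bounded $\mathcal A$-variation*, arXiv:2009.13513.

[AR2] A. Arroyo-Rabasa, *Complex-ellipticity, dimensional estimates and plane wave rigidity in $BV^{\mathbb A}$*, arXiv:2606.12061.

[AS] A. Arroyo-Rabasa, A. Skorobogatova, *A look into some of the fine properties of functions with bounded $\mathcal A$-variation*, arXiv:1911.08474.

[ASW] R. Ayoush, D. Stolyarov, M. Wojciechowski, *Sobolev martingales*, Rev. Mat. Iberoam. 37 (2021); arXiv:1811.08137.

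[BDG] D. Breit, L. Diening, F. Gmeineder, *On the trace operator for functions of bounded $\mathbb A$-variation*, Anal. PDE 13 (2020).

[CT] A. Chang, X. Tolsa, *Analytic capacity and projections*, J. Eur. Math. Soc. 22 (2020).

[D] G. David, *Wavelets and Singular Integrals on Curves and Surfaces*, Lecture Notes in Math. 1465, Springer, 1991.

[DG] L. Diening, F. Gmeineder, *Continuity points via Riesz potentials for $\mathbb C$-elliptic operators*, arXiv:1911.07327.

[DR] G. De Philippis, F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016).

[DS] G. David, S. Semmes, *Singular integrals and rectifiable sets in $\mathbb R^n$: Beyond Lipschitz graphs*, Astérisque 193 (1991).

[GRV] F. Gmeineder, B. Raiţă, J. Van Schaftingen, *On limiting trace inequalities for vectorial differential operators*, Indiana Univ. Math. J. 70 (2021); arXiv:1903.08633.

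[K] R. V. Kohn, *New estimates for deformations in terms of their strains*, Ph.D. thesis, Princeton, 1979.

[Ma] A. Mas, *Variation for singular integrals on Lipschitz graphs: $L^p$ and endpoint estimates*, Trans. Amer. Math. Soc. 365 (2013).

[MO] H. Martikainen, T. Orponen, *Characterising the big pieces of Lipschitz graphs property using projections*, J. Eur. Math. Soc. 20 (2018).

[MZ] N. Meyers, W. Ziemer, *Integral inequalities of Poincaré and Wirtinger type for BV functions*, Amer. J. Math. 99 (1977).

[Sch] T. Schmidt, *Isoperimetric conditions, lower semicontinuity, and existence results for perimeter functionals with measure data*, arXiv:2302.13396.

[SSS] D. Spector, C. Stockdale, D. Stolyarov, *An atomic decomposition for functions of bounded variation*, arXiv:2505.02053.

[St] D. Stolyarov, *Trace inequalities for Sobolev martingales*, arXiv:2211.13456.

[T1] X. Tolsa, *Analytic Capacity, the Cauchy Transform, and Non-homogeneous Calderón–Zygmund Theory*, Birkhäuser, 2014.

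[T2] X. Tolsa, *Jump formulas for singular integrals and layer potentials on rectifiable sets*, arXiv:1811.07837.

[VS] J. Van Schaftingen, *Limiting Sobolev inequalities for vector fields and canceling linear differential operators*, J. Eur. Math. Soc. 15 (2013).
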